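\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{mproposition}{Proposition}
\renewcommand{\themproposition}{\Alph{mproposition}}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maintheoremprecise}{Main Theorem (precise form)}
\newtheorem*{mcorollary}{Corollary}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}
\def\B{{\mathbb B}}
\def\D{{\mathcal D}}
\def\L{{\mathcal L}}
\def\K{{\mathcal K}}
\def\eps{\varepsilon}
\def\id{{\rm id}}
\def\O{{\rm O}}
\def\o{{\rm o}}
\DeclareMathOperator{\slope}{slope}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\sep}{\medskip\begin{center}$\diamond$\end{center}\medskip}

\title[Analytic Bernoulli maps near the identity]{Analytic perturbations of the identity of the two-torus with positive metric entropy}
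\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct area-preserving real-analytic diffeomorphisms of $\T^2$, arbitrarily close to the identity on any prescribed complex strip, which are Bernoulli and have non-zero Lyapunov exponents almost everywhere. This proves the analytic version of Herman's positive entropy conjecture on the torus. The identity may be replaced by any integrable map $(x,y)\mapsto(x,y+b(x))$ with $b$ analytic and periodic. The proof uses a slow passage through resonances, reminiscent of the slow parabolic implosion of Astorg, Buff, Dujardin, Peters and Raissy.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f$ be a smooth area-preserving diffeomorphism of a compact surface. By Pesin's formula, its {\em metric entropy} is positive exactly when the points with a non-zero Lyapunov exponent fill a set of positive area. An integrable map has zero entropy. This article is about whether an arbitrarily small {\em analytic} perturbation can change that.

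Far from integrable maps, examples abound. Katok \cite{katok} built $C^\infty$ Bernoulli diffeomorphisms on every surface, and analytic examples of positive entropy that are not Anosov were given by Przytycki \cite{przytycki} and Gerber \cite{gerber}. Near the identity the problem is much more constrained. Such a map is extremely close to the time-one map of an autonomous flow, and flows on surfaces have zero entropy.

Herman \cite{herman} conjectured that the identity of the disk is nevertheless a $C^\infty$ limit of area-preserving maps of positive metric entropy. The following results are the closest to ours.
\begin{itemize}
\item[-] Berger and Turaev \cite{bt} proved Herman's conjecture. Their $C^\infty$ perturbations have a chaotic island of positive area.
\item[-] Burago, Chen and Ivanov \cite{bci} deduced a $C^\infty$ result near integrable Hamiltonian flows.
\item[-] Berger, Gourmelon and Helfter \cite{bgh}, answering a question of Thouvenot, found maps $C^\infty$-close to the identity of $\T^2$ which are ergodic with a positive exponent for {\em some} smooth invariant volume.
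\item[-] In the analytic category, Gelfreich and Turaev \cite{gt} showed that the dynamics near a generic elliptic point approximates every area-preserving map of the disk. This gives no lower bound on the entropy, which may drop to zero under approximation.
\end{itemize}
The first three constructions use cut-off functions to achieve exact coincidences, and analytic maps do not allow this. To our knowledge, it was not known on any surface whether the identity is an analytic limit of area-preserving maps of positive metric entropy.

\begin{maintheorem}
The identity of $\T^2=\R^2/\Z^2$ is a limit, in the analytic topology, of area-preserving diffeomorphisms which are Bernoulli and have positive metric entropy.
\end{maintheorem}

The examples are built from elementary pieces. Put $e(t):=\exp(2\pi it)$, and let $X_h:=(\partial_2h,-\partial_1h)$ be the Hamiltonian vector field of a function $h$. For $k\in\Z^2\setminus\{0\}$ and $z\in\C$, the time-one map of $h(\xi)=\re\bigl(z\,e(k\cdot\xi)\bigr)$ is the {\em shear}
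\[S_{k,z}:=\id+X_h .\]
It extends to an entire automorphism of $\C^2$. Denote by $T_\gamma$ the translation by $\gamma\in\R^2$. A {\em word} is a map of the form
\begin{equation}\label{eq:word}
T_\gamma\circ S_{k_M,z_M}\circ\cdots\circ S_{k_1,z_1}.
\end{equation}

\begin{maintheoremprecise}
Let $\Delta>0$, and let $b_0$ be a $1$-periodic function, real on $\R$ and holomorphic near the strip $|\im x|\le\Delta$. For every $\delta>0$ there is a word $f$ such that
\[\sup_{|\im x|,\,|\im y|\le\Delta}\bigl|f(x,y)-(x,y+b_0(x))\bigr|<\delta,\]
and such that the induced diffeomorphism of $\T^2$ is Bernoulli for Lebesgue measure, with non-zero Lyapunov exponents almost everywhere.
\end{maintheoremprecise}

The first statement is the case $b_0=0$. Taking products yields symplectic examples on $\T^{2d}$ for every $d$. Our maps have a small non-zero flux, which is why KAM theory is no obstacle to their ergodicity. The flux is essential to the method, and we claim nothing about Hamiltonian maps or about the disk.

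\sep

A related argument is the construction of a wandering Fatou component by Astorg, Buff, Dujardin, Peters and Raissy \cite{abdpr}, which developed a suggestion of Lyubich. There, a slowly moving parameter carries orbits through a parabolic region, and suitable long iterates converge to a Lavaurs map. One arranges for this limit to have a robust property, an attracting fixed point, which the original map then inherits.

Our proof has a similar outline. Wherever $b(x)$ is rational, the map $(x,y+b(x))$ has a circle of parabolic periodic points. We let $x$ drift at speed $\eps\approx1/N$, so that orbits cross all these circles in $N$ steps, and we add a perturbation of size $\eps^{3/2}$. In Fatou coordinates, the $N$-th iterate converges to a limit which plays the role of the Lavaurs map. Each circle contributes a shear to it, and these shears can be prescribed. The jump at a single circle is the scattering on a resonance of averaging theory (see \cite[Chapter 6]{akn}). The proofs below use no theorem from \cite{abdpr} or \cite{akn}.

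Let $\D$ be the group of $C^\infty$ area-preserving diffeomorphisms of $\R^2$ commuting with integer translations. We use the same letter for an element of $\D$ and the map it induces on $\T^2$. Write $T_1:=T_{(1,0)}$ and $T_2:=T_{(0,1)}$.

Let $f\in\D$ be such that the first coordinate of $f-\id$ is positive. Following the terminology of \cite{bgh}, we call $G\in\D$ a {\em total renormalization} of $f$ if there are a basis $(\alpha,\beta)$ of $\Z^2$, a vector $\nu\in\Z^2$ and a diffeomorphism $\Phi$ of $\R^2$ with constant Jacobian such that
\begin{equation}\label{eq:renorm}
\Phi\circ f=T_\alpha\circ\Phi,\qquad \Phi\circ T_2=T_\beta\circ\Phi,\qquad \Phi\circ T_1^{-1}=T_\nu\circ G\circ\Phi .
\end{equation}
Thus $\Phi$ is a Fatou coordinate for $f$, and $G$ records what happens to the orbits of $f$ after one turn around the torus. If $L\in{\rm SL}(2,\Z)$, then $LGL^{-1}$ is also a total renormalization of $f$.

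For $k=(m,\ell)$ set $\slope(k):=m/\ell\in\Q\cup\{+\infty\}$. The word \eqref{eq:word} is {\em ordered} if $\slope(k_1)\le\cdots\le\slope(k_M)$. Here is the key convergence statement.

\begin{mproposition}\label{key}
Let $b$ be a non-constant real trigonometric polynomial such that $b(0)$ and the critical values of $b$ are irrational. Let $k_1,\dots,k_M\in\Z^2\setminus\{0\}$ and $0<x_1\le\dots\le x_M<1$ satisfy $b(x_j)=\slope(k_j)$. Let $\gamma\in\R^2$ and let $\K\subset\C^M$ be compact.

For large $N$ and $z\in\K$, there are an ordered word $f_{N,z}$ and a total renormalization $G_{N,z}$ of $f_{N,z}$, continuous in $z$ for the $C^\infty$ topology, with the following properties as $N\to\infty$, uniformly in $z$:
\begin{enumerate}
\item $f_{N,z}\to(x,y+b(x))$ uniformly on every strip $|\im x|,|\im y|\le\Delta$;
\item $G_{N,z}\to T_\gamma\circ S_{k_M,z_M}\circ\cdots\circ S_{k_1,z_1}$ in the $C^\infty$ topology.
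\end{enumerate}
\end{mproposition}

It is asked in \cite{bgh} whether, in the area-preserving category, every diffeomorphism isotopic to the identity is a total renormalization of a map close to the identity. On $\T^2$, Proposition \ref{key} gives this for a dense set of diffeomorphisms, with analytic perturbations.

\begin{mcorollary}
For all $\Delta,\delta>0$, the total renormalizations of the words which are $\delta$-close to the identity on the strip $|\im x|,|\im y|\le\Delta$ are $C^\infty$-dense in $\D$.
\end{mcorollary}

\sep

We also need a substitute for the attracting fixed point. Positive entropy is not known to be robust in $\D$, but Gerber \cite{gerber} discovered that it can persist under finitely many conditions. We express this with quadratic forms, as Lewowicz \cite{lewowicz} did.

A {\em Lyapunov form} for $G\in\D$ is a Lipschitz field $Q$ of quadratic forms on $\T^2$ for which there are a non-empty finite $G$-invariant set $\Sigma$, an integer $r\ge1$ and $c_0>0$ such that $Q$ is indefinite at every point outside $\Sigma$, and
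\begin{equation}\label{eq:lyap}
(G^*Q-Q)_\xi(\zeta)\ge c_0\,\dist(\xi,\Sigma)^r\,|\zeta|^2\qquad\text{for all }\xi\in\T^2,\ \zeta\in\R^2 .
\end{equation}
By a theorem of Katok and Burns (Theorem \ref{th:kb}), a map with a Lyapunov form is Bernoulli and has non-zero exponents almost everywhere.

\begin{mproposition}\label{model}
Some element of $\D$ has a Lyapunov form.
\end{mproposition}

\begin{mproposition}\label{persist}
Let $G\in\D$ have a Lyapunov form, with exponent $r$, and let $n\in\Z$. There are a closed ball $\B\subset\R^d$, a number $\delta_0>0$, and a family of ordered words
\[H_c=S_{k_d,c_dw_d}\circ\cdots\circ S_{k_1,c_1w_1}\qquad(c\in\B),\]
with fixed $w_i\in\C$ and fixed $k_i$ of slope less than $n$, such that the following holds. Every continuous family $(\widetilde G_c)_{c\in\B}$ in $\D$ satisfying $\sup_c\|\widetilde G_c-G\circ H_c\|_{C^{r+1}}<\delta_0$ contains a map with a Lyapunov form.
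\end{mproposition}

The ideas behind these two propositions are due to Katok and Gerber \cite{katok,gk,gerber}. We prove them in the form that we need.

\sep

Section \ref{sec:thm} derives the Main Theorem and the Corollary from the three propositions. The maps $f_{N,z}$ and their Fatou coordinates are defined in Section \ref{sec:fatou}, and Proposition \ref{key} is proved in Section \ref{sec:passing}. Sections \ref{sec:model} and \ref{sec:persist} contain the proofs of Propositions \ref{model} and \ref{persist}. The classical results we rely on are stated in Appendix \ref{app}.

\section{Existence of Bernoulli maps}\label{sec:thm}

We take Propositions \ref{key}, \ref{model} and \ref{persist} for granted in this section, and begin with two lemmas.

\begin{lemma}\label{transfer}
If a total renormalization $G$ of $f$ has a Lyapunov form, then so does $f$.
\end{lemma}

\begin{proof}
Let $\Phi$ be as in \eqref{eq:renorm}, and lift $Q$ and $\Sigma$ to $\R^2$. The set $\Sigma':=\Phi^{-1}(\Sigma)$ is closed, discrete, and invariant under $f$, $T_1$ and $T_2$. It therefore defines a finite $f$-invariant subset of $\T^2$.

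For $n\in\Z$, put $Q_n:=(T_1^{-n})^*\Phi^*Q=\Phi^*(G^n)^*Q$. These forms are locally Lipschitz, indefinite outside $\Sigma'$, and invariant under $f$ and $T_2$. They satisfy $T_1^*Q_{n+1}=Q_n$. By \eqref{eq:lyap}, on every compact set and for each $n$,
\begin{equation}\label{eq:incr}
Q_{n+1}-Q_n\ge c\,\dist(\cdot,\Sigma')^r\,|\cdot|^2\qquad\text{for some }c>0 .
\end{equation}
Interpolate by $Q_{n+t}:=(1-t)Q_n+tQ_{n+1}$ for $0\le t\le1$. Since $Q_n\le Q_{n+t}\le Q_{n+1}$, the form $Q_{n+t}$ takes both signs at each point outside $\Sigma'$.

Define $Q'$ at $\xi=(x,y)$ to be the value of $Q_x$ at $\xi$. This field is $\Z^2$-periodic and Lipschitz. If $x'$ is the first coordinate of $f(\xi)$, then $f^*Q'-Q'$ coincides at $\xi$ with $Q_{x'}-Q_x$. As $x'-x$ has a positive lower bound, \eqref{eq:incr} on the unit square shows that $Q'$ is a Lyapunov form for $f$.
\end{proof}

For $L\in{\rm SL}(2,\Z)$ we have $L^{-1}S_{k,z}L=S_{{}^tLk,z}$ and $L^{-1}T_\gamma L=T_{L^{-1}\gamma}$. So conjugating a word by $L$ moves its slopes and keeps its coefficients $z_j$.

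\begin{lemma}\label{slopes}
Let $k_1,\dots,k_M\in\Z^2\setminus\{0\}$ and let $J\subset\R$ be a non-empty open interval. There is $L\in{\rm SL}(2,\Z)$ such that the slopes of the ${}^tLk_j$ lie in $J$, in the same order as the slopes of the $k_j$.
\end{lemma}

\begin{proof}
The group ${\rm SL}(2,\Z)$ acts on slopes by M\"obius maps. One of these maps sends $\infty$ to a rational point of $J$, and it sends some half-line $(A,+\infty)$ increasingly into $J$. Let $n$ be an integer below all the given slopes. For a large integer $n'$, the map $t\mapsto n'-1/(t-n)$ sends these slopes increasingly into $(A,+\infty)$. Compose the two maps.
\end{proof}

\begin{lemma}\label{nearid}
Fix $\gamma$, $k_1,\dots,k_M$, a compact set $\K\subset\C^M$, and $\Delta,\delta>0$. The family of words \eqref{eq:word}, $z\in\K$, is a uniform $C^\infty$ limit of continuous families of total renormalizations of ordered words which are $\delta$-close to the identity on the strip $|\im x|,|\im y|\le\Delta$.
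\end{lemma}

\begin{proof}
Let $b(x):=\lambda\cos(2\pi Mx)$, with $\lambda>0$ irrational and so small that $|b|<\delta/2$ on the strip. By Lemma \ref{slopes}, we may assume after a conjugation that all slopes lie in $(-\lambda,\lambda)$. Then $b(x_j)=\slope(k_j)$ for some $x_j\in\bigl(\frac{j-1}M,\frac jM\bigr)$, and Proposition \ref{key} applies.
\end{proof}

Words are dense in $\D$ (Lemma \ref{dense}), so the Corollary follows.

\begin{proof}[Proof of the Main Theorem]~

\noindent{\bf Step 1.} {\em Some ordered word has a Lyapunov form.}
Let $G$ be given by Proposition \ref{model}. Let $(H_c)_{c\in\B}$ and $\delta_0$ be given by Proposition \ref{persist}, with $n=0$. By Lemma \ref{dense} there is a word $W$ with $\|W\circ H_c-G\circ H_c\|_{C^{r+1}}<\delta_0/2$ for all $c\in\B$.

Apply Lemma \ref{nearid} to the words $W\circ H_c$. We obtain a continuous family $(\widetilde G_c)$ of total renormalizations of ordered words, within $\delta_0$ of $(G\circ H_c)$. One of the $\widetilde G_c$ has a Lyapunov form. By Lemma \ref{transfer}, so does the corresponding ordered word, which we call $G'$.

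\medskip\noindent{\bf Step 2.} {\em Approximating $(x,y+b_0(x))$.}
Choose a non-constant real trigonometric polynomial $b$ with $|b-b_0|<\delta/2$ on the strip. After adding a small constant, $b(0)$ and the critical values of $b$ are irrational. Let $I\subset(0,1)$ be an open interval on which $b'>0$.

Apply Proposition \ref{persist} to $G'$, with $n$ below all the slopes of $G'$. This gives a family $(H'_c)$ such that the words $G'\circ H'_c$ are ordered. By Lemma \ref{slopes}, there is $L$ such that the words $L^{-1}\circ G'\circ H'_c\circ L$ are ordered and have their slopes in $b(I)$. These slopes are the values of $b$ at a non-decreasing sequence of points of $I$.

Proposition \ref{key} now provides words $f_{N,c}$ converging to $(x,y+b(x))$. After conjugation by $L$, their total renormalizations converge to $G'\circ H'_c$, uniformly in $c$, and depend continuously on $c$. For large $N$, one of these renormalizations has a Lyapunov form. The corresponding word $f=f_{N,c}$ has one too, by Lemma \ref{transfer}, and it is $\delta$-close to $(x,y+b_0(x))$ on the strip. Theorem \ref{th:kb} finishes the proof.
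\end{proof}

\section{Approximate Fatou coordinates}\label{sec:fatou}

In this section and the next, the data are those of Proposition \ref{key}, and $k_j=(m_j,\ell_j)$. Note that $\ell_j\ne0$. All estimates are for large $N$ and are uniform in $z\in\K$. We drop $N$ and $z$ from the notation when no confusion can arise.

\subsection{The drifting integrable map}
Let $B$ be the primitive of $b$ with $B(0)=0$. Set
\[\eps:=\frac1{N-\gamma_1}\qquad\text{and}\qquad\theta(x):=\frac{B(x)}\eps+\kappa x,\]
where $\kappa\in[0,1)$ is chosen so that $n_0:=\theta(1)-\gamma_2$ is an integer. We have $\theta(x+1)=\theta(x)+\theta(1)$. The function
\[g(x):=\theta(x+\eps)-\theta(x)\]
is a real trigonometric polynomial, and $g=b+\O(\eps)$ on every strip. Define
\[f_0(x,y):=\bigl(x+\eps,\ y+g(x)\bigr)\qquad\text{and}\qquad\Phi_0(x,y):=\bigl(x/\eps,\ y-\theta(x)\bigr).\]
The map $f_0$ is a word whose slopes are all $+\infty$. The map $\Phi_0$ has constant Jacobian, commutes with $T_2$, and satisfies
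\begin{equation}\label{eq:phi0}
\Phi_0f_0\Phi_0^{-1}=T_1,\qquad \Phi_0\,T_2^{-n_0}T_1^{-1}\,\Phi_0^{-1}=T_\gamma T_1^{-N}.
\end{equation}
We write $(u,\eta)=\Phi_0(x,y)$. These are the approximate Fatou coordinates.

\subsection{The perturbation}
The set of resonances of the harmonic $\ell_j$ is
\[\mathcal R_j:=\{x\in\R~;~\ell_jb(x)\in\Z\}.\]
It is finite modulo $1$ and contains $x_j$. By the irrationality assumptions, it contains no integer and no critical point of $b$. Choose a real trigonometric polynomial $a_j$ such that
\[a_j(x_j)=|\ell_jb'(x_j)|^{1/2}\qquad\text{and}\qquad a_j=0\ \text{ on }\mathcal R_j\setminus(x_j+\Z).\]
Define unimodular numbers $\omega_j$ by
\begin{equation}\label{eq:omega}
\omega_j^{-1}:=e\Bigl(\ell_j\theta(x_j)-\frac{m_jx_j}\eps\pm\frac18\Bigr),
\end{equation}
where $\pm$ is the sign of $\ell_jb'(x_j)$. Set
\[v(x,y):=\sum_{j=1}^Ma_j(x)\re\bigl(z_j\,\omega_j\,e(\ell_jy)\bigr).\]

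Expanding the $a_j$, we get $v=\sum_kv_k$ with $v_k(\xi)=\re\bigl(c_k\,e(k\cdot\xi)\bigr)$. Here $k$ ranges over a fixed finite set of vectors of finite slope, and the $c_k$ are bounded and continuous in $z$. Let $P$ be the composition of the shears $S_{k,\eps^{3/2}c_k}$, applied in a fixed order of non-decreasing slope. On every strip,
\begin{equation}\label{eq:P}
P=\id+\eps^{3/2}X_v+\O(\eps^3).
\end{equation}
We define
\[f=f_{N,z}:=f_0\circ P .\]
This is an ordered word satisfying assertion (1) of Proposition \ref{key}. On $\R^2$, the first coordinate of $f-\id$ is at least $\eps/2$.

\subsection{Exact Fatou coordinates}
Let $F:=\Phi_0f\Phi_0^{-1}$.

\begin{lemma}\label{exact}
There is an area-preserving diffeomorphism $\Psi$ of $\R^2$, continuous in $z$ and commuting with $T_2$, such that $\Psi F=T_1\Psi$. As $N\to\infty$, $\Psi$ and $\Psi^{-1}$ tend to the identity in $C^\infty$ on compact sets.
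\end{lemma}

\begin{proof}
The map $T_1^{-1}F=\Phi_0P\Phi_0^{-1}$ is the composition of the time-one maps of the Hamiltonians
\[\hat v_k(u,\eta):=\eps^{1/2}v_k\bigl(\eps u,\ \eta+\theta(\eps u)\bigr).\]
The derivative of $u\mapsto\theta(\eps u)$ is $b(\eps u)+\eps\kappa$. Hence $\hat v_k=\O(\eps^{1/2})$ in every $C^r(\R^2)$ norm.

Fix a smooth function $\chi$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,+\infty)$. Define $\widetilde F$ in the same way as $F$, with $\chi(u)\hat v_k$ in place of $\hat v_k$. Both $F$ and $\widetilde F$ preserve area, commute with $T_2$, and are $\O(\eps^{1/2})$-close to $T_1$ in every $C^r$ norm. In particular, they increase $u$ by at least $1/2$. Moreover, $\widetilde F=T_1$ for $u\le-2$, and $\widetilde F=F$ for $u\ge0$.

It follows that the sequences $T_1^n\widetilde F^{-n}$ and $\widetilde F^{-n}F^n$, and the sequences of their inverses, are stationary on each compact set from a rank independent of $N$ and $z$. Their limits $\Psi_1$ and $\Psi_2$ satisfy $\Psi_1\widetilde F=T_1\Psi_1$ and $\Psi_2F=\widetilde F\Psi_2$. On a compact set, each of them is a composition of a fixed number of maps tending to $T_1^{\pm1}$, with total exponent zero. Take $\Psi:=\Psi_1\Psi_2$.
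\end{proof}

\section{Passing through the resonances}\label{sec:passing}

\subsection{Outline of the proof}
We study one full turn of the orbits, seen in the approximate Fatou coordinates:
\[\L_N:=\Phi_0\circ T_2^{-n_0}T_1^{-1}f^N\circ\Phi_0^{-1}.\]
Write $S_j:=S_{k_j,z_j}$.

\begin{proposition}\label{lavaurs}
As $N\to\infty$, the entire maps $\L_N$ converge to $T_\gamma\circ S_M\circ\cdots\circ S_1$, locally uniformly on $\C^2$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{key}]
Put $\Phi:=\Psi\Phi_0$ and $G_{N,z}:=\Psi\L_N\Psi^{-1}$. Since $\L_N$ preserves area and commutes with $F$ and $T_2$, we have $G_{N,z}\in\D$. The relations \eqref{eq:renorm} hold with the standard basis and $\nu=(-N,n_0)$. By Proposition \ref{lavaurs}, the Cauchy estimates and Lemma \ref{exact}, assertion (2) holds on the unit square, and hence everywhere by periodicity.
\end{proof}

The proof of Proposition \ref{lavaurs} has three parts. We first show that the accumulated effect of each term of $v$ tends to a step function. We then remove the fast oscillations by a change of variable. What is left is the Euler scheme of a differential equation that can be solved explicitly.

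\subsection{Oscillating sums}
For $0\le n\le N$, set $t_n:=n\eps$ and
\[\sigma_{j,n}:=\eps^{1/2}\omega_j\sum_{0\le p<n}a_j(t_p)\,e\bigl(\ell_j\theta(t_p)\bigr).\]
Let $\sigma_j(t)$ be $0$ for $t<x_j$ and $1$ for $t\geq x_j$.

\begin{lemma}\label{sums}
The $\sigma_{j,n}$ are bounded independently of $n$ and $N$. If $t\in[0,1]\setminus\mathcal R_j$ and $n=n(N)$ satisfies $t_n\to t$, then $\sigma_{j,n}\to\sigma_j(t)$.
\end{lemma}

\begin{proof}
Write $a=a_j$ and $\ell=\ell_j$. Cut $[0,2]$ at the critical points of $b$ and at the points where $\ell b\in\frac12+\Z$. None of these points is in $\mathcal R_j$. On each of the resulting intervals, $b$ is monotone and $|\ell b-m|\le1/2$ for some integer $m$. On the corresponding range of $s$, the function $s\mapsto\ell\theta(\eps s)-ms$ has a monotone derivative, of modulus at most $3/4$.

By Lemma \ref{vdc}(1) and summation by parts, for every subinterval $I$ of such an interval,
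\[\eps^{1/2}\sum_{t_p\in I}a(t_p)\,e\bigl(\ell\theta(t_p)\bigr)=\eps^{-1/2}\int_Ia(x)\,e(\ell\kappa x)\,e\Bigl(\frac{\ell B(x)-mx}\eps\Bigr)dx+\O(\eps^{1/2}).\]
The critical points of the phase $\ell B(x)-mx$ belong to $\mathcal R_j$ and are non-degenerate. Lemma \ref{vdc}(2) gives the uniform bound. It also shows that, if the ends of $I$ stay away from $\mathcal R_j$, the right-hand side is a sum of contributions of the critical points in $I$, up to $\o(1)$.

The critical points in $[0,1]$ other than $x_j$ contribute $0$, because $a$ vanishes there. At $x_j$ we have $m=m_j$, and the contribution is $\omega_j^{-1}$ by \eqref{eq:omega} and the choice of $a(x_j)$.
\end{proof}

We write $\sigma_n:=(\sigma_{1,n},\dots,\sigma_{M,n})$ and $\sigma(t):=(\sigma_1(t),\dots,\sigma_M(t))$. Since $t_N\to1$, the lemma and dominated convergence give
\begin{equation}\label{eq:L1}
\sum_{n<N}\int_{t_n}^{t_{n+1}}|\sigma_n-\sigma(t)|\,dt\longrightarrow0\qquad\text{and}\qquad\sigma_N\longrightarrow(1,\dots,1).
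\end{equation}

\subsection{Removing the fast oscillations}
Let $(u,\eta)$ range over a compact subset of $\C^2$. Define $u_n$ and $\psi_n$ by
\[f^n\circ\Phi_0^{-1}(u,\eta)=\bigl(t_n+\eps u_n,\ \theta(t_n)+\psi_n\bigr).\]
Then $u_0=u$ and $\psi_0=\eta+b(0)u+\O(\eps)$.

Assume for the moment that $(u_n,\psi_n)$ lies in a fixed compact set. Since $t_n$ and $\theta(t_n)$ are real, the orbit point lies in a fixed strip, where \eqref{eq:P} holds. The first coordinate of $f=f_0\circ P$ gives
\begin{equation}\label{eq:u}
u_{n+1}=u_n+\eps^{1/2}\,\partial_2v\bigl(t_n,\theta(t_n)+\psi_n\bigr)+\O(\eps^{3/2}).
\end{equation}
The map $P$ sends our point to $\bigl(t_n+\eps u_{n+1},\ \theta(t_n)+\psi_n+\O(\eps^{3/2})\bigr)$, and $\theta(t_{n+1})-\theta(t_n)=g(t_n)$. Therefore
\begin{equation}\label{eq:psi}
\begin{aligned}
\psi_{n+1}&=\psi_n+g(t_n+\eps u_{n+1})-g(t_n)+\O(\eps^{3/2})\\
&=\psi_n+\eps\,b'(t_n)\,u_n+\O(\eps^{3/2}).
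\end{aligned}
\end{equation}

For $\sigma\in\C^M$ and $\psi\in\C$, set
\[K(\sigma,\psi):=\sum_{j=1}^M\pi i\ell_j\Bigl(z_j\sigma_j\,e(\ell_j\psi)-\overline{z_j\sigma_j}\,e(-\ell_j\psi)\Bigr).\]
This function is $\R$-linear in $\sigma$ and entire in $\psi$. Equation \eqref{eq:u} reads
\[u_{n+1}=u_n+K(\sigma_{n+1}-\sigma_n,\psi_n)+\O(\eps^{3/2}).\]
Introduce the corrected variable $\hat u_n:=u_n-K(\sigma_n,\psi_n)$. The $\sigma_n$ are bounded, $\sigma_{n+1}-\sigma_n=\O(\eps^{1/2})$, and $\psi_{n+1}-\psi_n=\O(\eps)$. Hence
\begin{align*}
\hat u_{n+1}-\hat u_n&=K(\sigma_{n+1},\psi_n)-K(\sigma_{n+1},\psi_{n+1})+\O(\eps^{3/2})\\
&=-\partial_\psi K(\sigma_n,\psi_n)\,(\psi_{n+1}-\psi_n)+\O(\eps^{3/2}).
\end{align*}
Together with \eqref{eq:psi}, this shows that $Z_n:=(\hat u_n,\psi_n)$ satisfies
\begin{equation}\label{eq:euler}
Z_{n+1}=Z_n+\eps\,V(t_n,\sigma_n,Z_n)+\O(\eps^{3/2}),
\end{equation}
where
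\[V(t,\sigma,\hat u,\psi):=b'(t)\,\bigl(\hat u+K(\sigma,\psi)\bigr)\cdot\bigl(-\partial_\psi K(\sigma,\psi),\ 1\bigr).\]
Note that $(u_n,\psi_n)$ is bounded if and only if $Z_n$ is. So \eqref{eq:euler} holds, with a uniform error term, whenever $Z_n$ lies in a fixed compact set.

\subsection{The limit equation}
We solve
\begin{equation}\label{eq:ode}
\dot Z=V\bigl(t,\sigma(t),Z\bigr),\qquad Z(0)=\bigl(u,\ \eta+b(0)u\bigr)
\end{equation}
on $[0,2]$. Let $(u^j,\eta^j):=S_j\circ\cdots\circ S_1(u,\eta)$ for $0\le j\le M$, and put $x_0:=0$ and $x_{M+1}:=2$. For $x_j\le t<x_{j+1}$, define $Z(t)=(\hat u(t),\psi(t))$ by
\[\psi(t):=\eta^j+b(t)u^j,\qquad\hat u(t):=u^j-K\bigl(\sigma(t),\psi(t)\bigr).\]
Differentiating shows that \eqref{eq:ode} holds between consecutive $x_j$.

The Hamiltonian of $S_j$ is a function of $\psi=\eta+b(x_j)u$, because $b(x_j)=m_j/\ell_j$. Thus $S_j$ preserves $\psi$, and it adds to $u$ the quantity
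\[\pi i\ell_j\bigl(z_j\,e(\ell_j\psi)-\overline{z_j}\,e(-\ell_j\psi)\bigr).\]
This is the change in $K(\sigma,\psi)$ when $\sigma_j$ passes from $0$ to $1$. Consequently $Z$ is continuous at each $x_j$, also when several $x_j$ coincide. It is a Lipschitz solution of \eqref{eq:ode}, and it stays in a compact set independent of $(u,\eta)$ and $z$.

\begin{proof}[Proof of Proposition \ref{lavaurs}]
Let $E_n:=|Z_n-Z(t_n)|$, so that $E_0=\O(\eps)$. The function $V$ is Lipschitz on bounded sets. As long as $E_n\le1$, equations \eqref{eq:euler} and \eqref{eq:ode} give
\[E_{n+1}\le(1+C\eps)E_n+C\int_{t_n}^{t_{n+1}}|\sigma_n-\sigma(t)|\,dt+C\eps^{3/2}.\]
We have $N\eps\le2$. By \eqref{eq:L1} and Gronwall's inequality, for large $N$ the condition $E_n\le1$ persists up to $n=N$, and $\max_nE_n\to0$. Using the second part of \eqref{eq:L1}, we conclude that
\[u_N\to u^M\qquad\text{and}\qquad\psi_N\to\eta^M+b(1)u^M .\]
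Finally,
\[\Phi_0f^N\Phi_0^{-1}(u,\eta)=\bigl(N+u_N,\ \psi_N-b(1)u_N+\O(\eps)\bigr).\]
By \eqref{eq:phi0}, $\L_N(u,\eta)$ converges to $(u^M,\eta^M)+\gamma$, uniformly on the given compact set.
\end{proof}

\section{A map with a Lyapunov form}\label{sec:model}

We prove Proposition \ref{model} by slowing down a pseudo-Anosov map near its singularities, as in \cite{katok,gk}.

\subsection{The pseudo-Anosov map}
By a theorem of Kra \cite{kra}, pushing a marked point along a filling loop of the once-punctured torus defines a pseudo-Anosov class of the twice-punctured torus. Fill in the punctures and pass to a power. We obtain a homeomorphism $\Theta$ of the torus, isotopic to the identity, and a non-empty finite set $\Sigma$ of fixed points, with the following structure.
\begin{itemize}
\item Outside $\Sigma$ there are flat charts $s=(s_1,s_2)$ with transitions $s\mapsto\pm s+{\rm const}$. In these charts $D\Theta=\pm{\rm diag}(\Lambda,\Lambda^{-1})$, with $\Lambda=\exp(\mu)>1$.
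\item A neighborhood of each point of $\Sigma$ is a flat cone of angle $p\pi$, with $p\ge1$. There we write $s_1+is_2=\rho\exp(i\vartheta)$ with $\vartheta\in\R/p\pi\Z$, and $\Theta$ is the time-one map of $Y_0:=\mu(s_1\partial_{s_1}-s_2\partial_{s_2})$.
\end{itemize}
The quadratic form $Q:=ds_1^2-ds_2^2$ and the area form $ds_1\wedge ds_2$ are well defined outside $\Sigma$. We have
\begin{equation}\label{eq:theta}
\Theta^*Q-Q=(\Lambda^2-1)\,ds_1^2+(1-\Lambda^{-2})\,ds_2^2>0 .
\end{equation}

\subsection{Slowing down}
Work near a point of $\Sigma$ of angle $p\pi$, and fix a small $\rho_0>0$. Choose a smooth non-decreasing function $\phi:(0,\infty)\to(0,1]$ such that $\phi(t)=t^{p/(p+2)}$ near $0$ and $\phi(t)=1$ for $t\ge\rho_0^2$. Put
\[Y:=\phi(\rho^2)\,Y_0\qquad\text{and}\qquad\Omega:=\frac{ds_1\wedge ds_2}{\phi(\rho^2)} .\]
Let $G$ be the time-one map of $Y$ on the disks $\rho<2\Lambda\rho_0$, and let $G=\Theta$ elsewhere. The two definitions agree for $\Lambda\rho_0<\rho<2\Lambda\rho_0$. The map $G$ is a homeomorphism isotopic to $\Theta$. It preserves $\Omega$, because $Y$ is the Hamiltonian field of $\mu s_1s_2$ with respect to $\Omega$.

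At the cone point we use the chart
\[w:=\rho^{2/(p+2)}\exp(2i\vartheta/p).\]
Near $w=0$ we have $\phi(\rho^2)=|w|^p$, and $\Omega$ is a constant multiple of the Euclidean area form of the $w$-plane. The Hamiltonian is
\[\mu s_1s_2=\frac\mu2\,\rho^2\sin2\vartheta=\frac\mu2\,|w|^2\im(w^p),\]
a polynomial in $\re w$ and $\im w$. So the flat charts and the charts $w$ define a smooth structure in which $\Omega$ is a smooth area form and $G$ is a diffeomorphism.

\subsection{The Lyapunov inequality}
The coordinates $s_i$ are homogeneous of degree $(p+2)/2$ in $w$. Hence the coefficients of $Q$ in the chart $w$ are homogeneous of degree $p\ge1$ and smooth away from $0$. So $Q$, extended by $0$ on $\Sigma$, is Lipschitz. For the same reason, the flat metric is comparable to $|w|^p|dw|^2$.

Let $\zeta(t)$ be a tangent vector transported by the flow of $Y$. In flat coordinates,
\[\dot\zeta_1=\mu\phi\,\zeta_1+2\mu\phi'\,s_1\,(s\cdot\zeta),\qquad\dot\zeta_2=-\mu\phi\,\zeta_2-2\mu\phi'\,s_2\,(s\cdot\zeta).\]
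It follows that
\begin{equation}\label{eq:dQ}
\frac d{dt}Q(\zeta)=2\mu\phi\,(\zeta_1^2+\zeta_2^2)+4\mu\phi'\,(s\cdot\zeta)^2\ge2\mu\phi\,(\zeta_1^2+\zeta_2^2).
\end{equation}
The function $t\phi'(t)$ is bounded. So in time $1$, both $\rho$ and the flat norm of $\zeta$ change by a bounded factor. Integrating \eqref{eq:dQ} gives
\[G^*Q-Q\ge c\,|w|^{2p}\,|dw|^2\]
near the cone point, for some $c>0$. Away from $\Sigma$, the form $G^*Q-Q$ is continuous, and it is positive definite by \eqref{eq:theta} and \eqref{eq:dQ}. Thus \eqref{eq:lyap} holds with $r=2\max p$.

By Moser's theorem \cite{moser}, we may identify our surface smoothly with $\T^2$ so that $\Omega$ becomes a constant multiple of the standard area form. Since $G$ is isotopic to the identity, it lifts to an element of $\D$. This proves Proposition \ref{model}.\qed

\section{Persistence in finite codimension}\label{sec:persist}

We prove Proposition \ref{persist}. Let $Q$, $\Sigma$, $r$ and $c_0$ be as in \eqref{eq:lyap}.

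\medskip\noindent{\bf Step 1.} {\em There is $\delta_1>0$ with the following property. If $\widetilde G\in\D$ has the same $r$-jets as $G$ on $\Sigma$, and $\|\widetilde G-G\|_{C^{r+1}}<\delta_1$, then $Q$ is a Lyapunov form for $\widetilde G$.}

The set $\Sigma$ is invariant under $\widetilde G$, and Taylor's formula gives
\[|\widetilde G-G|+|D\widetilde G-DG|\le C\delta_1\dist(\cdot,\Sigma)^r .\]
As $Q$ is Lipschitz, $\|\widetilde G^*Q-G^*Q\|\le C'\delta_1\dist(\cdot,\Sigma)^r$. It suffices to take $\delta_1\le1$ with $C'\delta_1<c_0/2$.

\medskip\noindent{\bf Step 2.} {\em Shears of slope less than $n$ generate all the jets.}

Lift each point $o\in\Sigma$ to $\R^2$. Consider the $r$-jets at $o$ of maps with Jacobian $1+\O(|\xi-o|^r)$. They form a manifold, the product of $\R^2$ and an algebraic group. Let $\mathcal J$ be the product of these manifolds over $o\in\Sigma$. Every $H\in\D$ has a jet $j^r_\Sigma H\in\mathcal J$. The tangent space $E$ of $\mathcal J$ at the identity consists of the $r$-jets on $\Sigma$ of divergence-free vector fields, that is, of the jets $j^r_\Sigma X_h$.

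Let $\Gamma:=\{(m,\ell)\in\Z^2~;~\ell>0,\ m/\ell<n\}$. We claim that $E$ is spanned by the jets obtained from $h=\re\bigl(w\,e(k\cdot\xi)\bigr)$, with $k\in\Gamma$ and $w\in\C$.

Suppose not. Then there is a non-zero real distribution $\tau$ on $\T^2$, supported on $\Sigma$, such that $\tau\bigl(e(k\cdot\xi)\bigr)=0$ for all $k\in\Gamma$. Let $o$ be a point of its support, and let $\nu$ be the order of $\tau$ at $o$. Choose a homogeneous polynomial $q_0$ of degree $\nu$ in $\xi-o$ on which the part of $\tau$ at $o$ takes the value $1$.

Trigonometric polynomials realize all finite jets on $\Sigma$. So there is a trigonometric polynomial $q$ which agrees with $q_0$ to high order at $o$ and vanishes to high order on the rest of $\Sigma$. Then $q\tau$ is the Dirac mass at $o$, and
\[\tau\bigl(q(\xi)\,e(k\cdot\xi)\bigr)=e(k\cdot o)\ne0\qquad\text{for all }k\in\Z^2 .\]
But if $k$ is far from the boundary of the cone $\Gamma$, all the frequencies of $q(\xi)e(k\cdot\xi)$ lie in $\Gamma$, and the left-hand side vanishes. This contradiction proves the claim.

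\medskip\noindent{\bf Step 3.} {\em Conclusion.}

Extract from this spanning set a basis of $E$, given by pairs $(k_i,w_i)$ for $1\le i\le d$, numbered by non-decreasing slope. Define $H_c$ as in the statement. The map $\iota:c\mapsto j^r_\Sigma H_c$ sends $0$ to the jet of the identity, and its derivative there is invertible. Choose a closed ball $\B$ centered at $0$ such that $\iota$ is a diffeomorphism near $\B$ and $\|G\circ H_c-G\|_{C^{r+1}}<\delta_1/2$ on $\B$.

Let $\delta_0<\delta_1/2$ be small, and let $(\widetilde G_c)$ be as in the statement. The map
\[\B\ni c\longmapsto\iota^{-1}\bigl(j^r_\Sigma(G^{-1}\circ\widetilde G_c)\bigr)\in\R^d\]
is well defined and continuous, and it moves each point by less than the radius of $\B$. By Brouwer's theorem it vanishes at some $c$. For this value, $\widetilde G_c$ and $G$ have the same $r$-jets on $\Sigma$, and Step 1 applies.\qed

\appendix

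\section{Classical tools}\label{app}

\subsection{Invariant cones}
The next statement is a special case of the criteria of Katok and Burns \cite[Theorems 2.1 and 4.1]{kb}. The part about exponents is due to Wojtkowski \cite{wojtkowski}.

\begin{theorem}\label{th:kb}
Let $f$ be a $C^\infty$ area-preserving diffeomorphism of a closed surface, and let $U$ be a connected invariant open set of full area. Suppose that $U$ carries a continuous field $Q$ of indefinite quadratic forms such that $f^*Q-Q$ is positive definite at every point. Then the Lyapunov exponents of $f$ are non-zero almost everywhere, and $f$ is Bernoulli. In particular, its metric entropy is positive.
\end{theorem}

In the language of \cite{kb}, the cones $\{Q\ge0\}$ form a continuous, strictly invariant family of symplectic cones on $U$. For a Lyapunov form we take $U=\T^2\setminus\Sigma$.

\subsection{Products of shears}

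\begin{lemma}\label{dense}
Words are dense in $\D$ for the $C^\infty$ topology.
\end{lemma}

\begin{proof}
By \cite{ee} and \cite{moser}, every $G\in\D$ is joined to the identity by a smooth path $(G_t)$ in $\D$. The generating vector field is periodic and divergence-free, so it has the form $X_{h_t}+\gamma'(t)$, with $h_t$ periodic and $\gamma(0)=0$. The path $T_{-\gamma(t)}\circ G_t$ is then generated by a periodic Hamiltonian.

Approximate this Hamiltonian by one which is piecewise constant in time and a trigonometric polynomial in space. The flow of a trigonometric polynomial is a limit of compositions of the flows of its monomials, by the Lie--Trotter formula, and those flows are shears. Both approximations hold in every $C^r$ norm, as one sees by applying them to the flows induced on $r$-jets.
\end{proof}

\subsection{Oscillating sums and integrals}
Part (1) below is \cite[Lemma 4.8]{titchmarsh}. Part (2) combines van der Corput's estimate with the stationary phase formula \cite[Chapter VIII, \S1]{stein}.

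\begin{lemma}\label{vdc}~
\begin{enumerate}
\item If $\Xi$ is a real function on a bounded interval $I$, with $\Xi'$ monotone and $|\Xi'|\le3/4$, then $\sum_{p\in I\cap\Z}e(\Xi(p))-\int_Ie(\Xi(s))\,ds$ is bounded by an absolute constant.
\item Let $\Xi$ be a smooth real function on a compact interval $I_0$, whose critical points are interior and non-degenerate. Let $a$ range over a bounded subset of $C^\infty(I_0)$. Then $\eps^{-1/2}\int_Ia\,e(\Xi/\eps)$ is bounded, uniformly in $\eps\in(0,1]$ and in the subinterval $I\subset I_0$. If the ends of $I$ stay away from the critical points, then as $\eps\to0$ it equals
\[\sum_{x\in I,\ \Xi'(x)=0}\frac{a(x)}{|\Xi''(x)|^{1/2}}\;e\Bigl(\frac{\Xi(x)}\eps+\frac{{\rm sign}\,\Xi''(x)}8\Bigr)+\o(1).\]
\end{enumerate}
\end{lemma}

\end{document}
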